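\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vac}{\xi_{\varnothing}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\AlgLat}{\operatorname{Alg}\operatorname{Lat}}

\begin{document}

\title{The structure of a tuple with an isometric functional calculus}
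\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a commuting tuple of operators with an isometric $H^{\infty}$ functional calculus and a normal boundary dilation. We prove that every weak-* continuous functional on the algebra it generates is a vector functional, and that this algebra is reflexive. This extends the theorems of Bercovici, Chevreau and Brown--Chevreau to several variables. It implies that two commuting contractions with dominating Taylor spectrum have a common invariant subspace. We also show that the noncommutative analogue is false: a weak-* closed copy of the noncommutative analytic Toeplitz algebra can be weakly dense in $B(H)$.
\end{abstract}

\maketitle

\section{Introduction}

A tuple of operators is said to have an \textbf{isometric functional calculus} if its polynomial functional calculus extends to an isometric, weak-* continuous representation of the appropriate algebra of bounded analytic functions. This determines the weak-* closed algebra generated by the tuple as an abstract algebra. The subject of this paper is what it determines about the action of that algebra on the Hilbert space.

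For a single contraction, the answer is the main achievement of the theory of dual algebras. Bercovici \cite{Ber88} and Chevreau \cite{Che88} proved that every weak-* continuous functional on the algebra has the form $A\mapsto(Ax,y)$, and Brown and Chevreau \cite{BC88} proved that the algebra is reflexive. Kennedy \cite{Ken13} established the same conclusions for an absolutely continuous tuple of $n\geq2$ isometries with orthogonal ranges, and this is the basis of his Lebesgue--von Neumann--Wold decomposition. We ask whether they hold for tuples that are only contractive.

Our main result is a positive answer in the commutative case. Let $\cF$ be any weak-* closed unital subalgebra of some $L^{\infty}(\mu)$, and let $\cA$ be its image under a weak-* continuous, completely bounded representation that is bounded below. We prove that every weak-* continuous functional on $\cA$ is a vector functional, and that $\cA$ is reflexive (Theorem \ref{thm:reflexive}). This applies to $H^{\infty}(\Omega)$ for every bounded domain $\Omega$ in $\mathbb{C}^{n}$. It covers commuting tuples with an isometric functional calculus and a normal boundary dilation over the polydisk or the ball. For two commuting contractions, the dilation exists automatically.

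Here even the existence of one invariant subspace has been a long-standing problem. Eschmeier \cite{Esc97,Esc01} found invariant subspaces when there is a dilation and the Harte spectrum is dominating (see also \cite{KO04}), and he proved reflexivity for subnormal tuples with an isometric functional calculus over the ball \cite{Esc99}. The isometric functional calculus over the bidisk was studied in \cite{BL93}. When the Taylor spectrum is dominating, invariant subspaces were obtained by Albrecht and Ptak for doubly commuting contractions \cite{AP98}, by Didas for pairs with a boundary dilation over a strictly pseudoconvex set \cite{Did05}, and by Ambrozie and M\"uller under a stability hypothesis \cite{AM09}. The last paper records the problem of whether a dominating Taylor spectrum suffices for tuples satisfying von Neumann's inequality. Corollary \ref{cor:taylor} solves it for all tuples with a dilation over the polydisk or the ball, and hence for all pairs of commuting contractions. We do not settle the case of tuples with no dilation.

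The main result rests on a factorization theorem for linear spaces of commuting operators (Theorem \ref{thm:open}). It says that every approximate factorization of a functional is close to an exact one. The proof is variational and uses no function theory.

Our second result is a negative answer in the noncommutative case. For every $n\geq2$ there is a contractive $n$-tuple with a completely isometric functional calculus which generates $B(H)$ as a weakly closed algebra (Theorem \ref{thm:counter}). So Kennedy's theorem does not extend from isometric tuples to contractive tuples.

Section \ref{sec:motivation} recalls the case of one contraction and explains our method. Section \ref{sec:background} collects the background material. The factorization theorem is proved in Section \ref{sec:factor}, and reflexivity is proved in Section \ref{sec:reflexive}. Sections \ref{sec:commuting} and \ref{sec:noncommuting} treat commuting and noncommuting tuples respectively.

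\section{Motivation}\label{sec:motivation}

Brown, Chevreau and Pearcy proved that a contraction has an invariant subspace if its spectrum is dominating in the disk \cite{BCP79}, and later that it is enough for the spectrum to contain the circle \cite{BCP88}. Both theorems reduce to the case of a contraction $T$ with an isometric $H^{\infty}$ functional calculus. In that case one looks for vectors $x$ and $y$ satisfying
\[
(f(T)x,y)=f(0),\quad f\in H^{\infty}.
\]
Then either $Tx=0$, or $Tx$ generates a nontrivial invariant subspace.

The vectors are constructed by successive approximation (see \cite{BFP85}). Each correction to $x$ and $y$ produces two cross terms, which have to be controlled. For one contraction this is done by splitting the isometric dilation into a shift and a unitary. There is no comparable decomposition for a commuting tuple.

The following informal argument suggests that commutativity alone should control the cross terms. Let $\tau$ be a functional on a space of commuting operators, and write $[x\otimes y]$ for the functional $A\mapsto(Ax,y)$. Suppose that $\|\tau-[x\otimes y]\|$ attains a nonzero minimum, at a point where the norm is smooth. The gradient of the norm there is an operator $h$ of norm one in the space. The first variation gives $hx=0$ and $h^{*}y=0$. By commutativity, for all vectors $a,b$ and real $t$,
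\[
[(x+tha)\otimes(y+th^{*}b)]=[x\otimes y]+t^{2}[ha\otimes h^{*}b].
\]
The cross terms have vanished, and minimality forces $h^{3}=0$. This cannot happen in an algebra of functions.

In reality the minimum need not be attained, the norm is not smooth, and we need bounds on $x$ and $y$. We will use a dilation to construct a penalty term that deals with all three difficulties.

\section{Background and preliminaries}\label{sec:background}

\subsection{Dual algebras}

Throughout, $H$ is a separable complex Hilbert space. For a weak-* closed subspace $\cS$ of $B(H)$, let $\cS_{*}$ denote the space of weak-* continuous linear functionals on $\cS$. We write $[x\otimes y]$ for the element $A\mapsto(Ax,y)$ of $\cS_{*}$. The space $\cS$ has \textbf{property $\mathbb{A}_{1}(r)$} if, for every $\epsilon>0$, every $\tau$ in $\cS_{*}$ can be written as $[x\otimes y]$ with $\|x\|\|y\|\leq(r+\epsilon)\|\tau\|$.

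For a unital weak-* closed algebra $\cA$, let $\AlgLat\cA$ denote the algebra of operators that preserve every closed invariant subspace of $\cA$. Thus $B$ belongs to $\AlgLat\cA$ if and only if $(Bx,y)=0$ whenever $[x\otimes y]=0$ on $\cA$. The algebra $\cA$ is \textbf{reflexive} if $\cA=\AlgLat\cA$, and in this case it is weakly closed. We write $\mathrm{W}(T)$ for the weakly closed unital algebra generated by a tuple $T$, and $r(A)$ for the spectral radius of $A$.

\subsection{Normal dilations}

\begin{defn}\label{def:dilation}
A subspace $\cS$ of $B(H)$ has a \textbf{normal dilation with bound $\kappa$} if there are a commutative von Neumann algebra $\cN$ on a Hilbert space $K$ and isometries $V,W:H\to K$ such that every $A$ in $\cS$ can be written as $A=V^{*}fW$, with $f\in\cN$ and $\|f\|\leq\kappa\|A\|$.
\end{defn}

\begin{lem}\label{lem:cb}
Let $\Theta$ be a completely bounded map from a subspace of a commutative unital $\mathrm{C}^{*}$-algebra into $B(H)$. Suppose that every $A$ in $\cS$ equals $\Theta(f)$ for some $f$ with $\|f\|\leq C\|A\|$. Then $\cS$ has a normal dilation with bound $C\|\Theta\|_{cb}$.
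\end{lem}

\begin{proof}
By the extension and representation theorems for completely bounded maps \cite[Theorems 8.2 and 8.4]{Pau02}, we have $\Theta(f)=\|\Theta\|_{cb}V_{0}^{*}\pi(f)W_{0}$, where $\pi$ is a $*$-representation of the $\mathrm{C}^{*}$-algebra on a space $K_{0}$, and $V_{0},W_{0}$ are contractions. Let $K=K_{0}\oplus H$ and $Vx=V_{0}x\oplus(I-V_{0}^{*}V_{0})^{1/2}x$, and define $W$ in the same way from $W_0$. Let $\cN$ be generated by the operators $\pi(f)\oplus0$.
\end{proof}

\subsection{The noncommutative functional calculus}

We use the notation of \cite{Ken13}. The Fock space $F_{n}^{2}$ has an orthonormal basis $\{\xi_{w}\}$ indexed by the words in $\{1,\ldots,n\}$. We put $L_{i}\xi_{w}=\xi_{iw}$ and $R_{i}\xi_{w}=\xi_{wi}$. The \textbf{noncommutative analytic Toeplitz algebra} $\cL_{n}$ is the weak-* closed unital algebra generated by $L_{1},\ldots,L_{n}$. It equals the commutant of $R_{1},\ldots,R_{n}$ \cite{DP99}. The Fourier coefficients of $f\in\cL_{n}$ are $a_{w}=(f\vac,\xi_{w})$, and they satisfy $\sum|a_{w}|^{2}\leq\|f\|^{2}$.

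A tuple $T=(T_{1},\ldots,T_{n})$ is \textbf{contractive} if the row $[T_{1}\ \cdots\ T_{n}]$ has norm $\rho\leq1$, and \textbf{strictly contractive} if $\rho<1$. In the second case,
\[
f\mapsto f(T)=\sum_{k\geq0}\sum_{|w|=k}a_{w}T_{w}
\]
is a weak-* continuous, completely contractive representation of $\cL_{n}$ \cite{Pop95}. The row $[T_{w}]_{|w|=k}$ has norm at most $\rho^{k}$, so
\begin{equation}\label{eq:strict}
\|f(T)\|\leq(1-\rho^{2})^{-1/2}\|f\vac\|.
\end{equation}
The same bound on the rows shows that $f(T')\to f(T)$ in norm as $T'\to T$, uniformly for $\|f\|\leq1$.

\section{Factorization for commuting operators}\label{sec:factor}

In this section $\cS$ is a nonzero weak-* closed subspace of $B(H)$ whose elements commute with each other. We assume that $\cS$ has a normal dilation with bound $\kappa$, and that for some $c>0$,
\begin{equation}\label{eq:cube}
\|A^{3}\|\geq c\|A\|^{3},\quad A\in\cS.
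\end{equation}
Let $\cN$, $K$, $V$ and $W$ be as in Definition \ref{def:dilation}. Put $E(f)=V^{*}fW$ and
\[
\cC=\{f\in\cN:\|f\|\leq1,\ E(f)\in\cS\}.
\]
This set is convex and weak-* compact, and $E(\cC)$ contains every element of $\cS$ of norm at most $1/\kappa$. Hence
\[
\|\sigma\|_{\cC}=\max_{f\in\cC}\re\sigma(E(f))
\]
is a norm on $\cS_{*}$ satisfying $\kappa^{-1}\|\sigma\|\leq\|\sigma\|_{\cC}\leq\|\sigma\|$.

\subsection{The variational problem}

Fix $x_{0},y_{0}$ in $H$ and $\tau$ in $\cS_{*}$, and suppose that $d=\|\tau-[x_{0}\otimes y_{0}]\|_{\cC}$ is positive. Set
\[
\delta=\frac{c}{288\kappa^{3}},\qquad\delta_{i}=2^{-i-1}\delta\quad(i\geq0),\qquad\eta=\frac{d}{4}.
\]
Choose vectors $e_{j}$ spanning a dense subspace of $WH$, with $\sum_{j}\|e_{j}\|^{2}=\eta$.

We parametrize the corrections to $x_{0}$ and $y_{0}$ by vectors in the dilation space. For $v=(k,l)$ in $K\oplus K$, let
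\[
x(v)=x_{0}+V^{*}k,\qquad y(v)=y_{0}+W^{*}l,\qquad\tau_{v}=\tau-[x(v)\otimes y(v)].
\]
Let $\cN$ act diagonally on $K\oplus K$. For $f$ in $\cC$, put $p(v,f)=2\|v\|^{2}-\|fv\|^{2}$, so that
\[
\|v\|^{2}\leq p(v,f)\leq2\|v\|^{2}.
\]
Given $v_{0}=0,v_{1},\ldots,v_{m}$ in $K\oplus K$, define
\[
F_{m}(v,f)=\re\tau_{v}(E(f))-\sum_{j}\|fe_{j}\|^{2}+\sum_{i=0}^{m}\delta_{i}\,p(v-v_{i},f)
\]
and $\Psi_{m}(v)=\max_{f\in\cC}F_{m}(v,f)$. For a bounded infinite sequence $(v_{i})$, we write $F$ and $\Psi$ for the same expressions with $m=\infty$. The maxima exist because these functions of $f$ are weak-* upper semicontinuous. Each $\Psi_{m}$ is continuous, $\Psi_{m}$ increases pointwise to $\Psi$, and
\begin{equation}\label{eq:lower}
\Psi_{m}(v)\geq\|\tau_{v}\|_{\cC}-\eta+\sum_{i=0}^{m}\delta_{i}\|v-v_{i}\|^{2}.
\end{equation}

The next lemma is the construction in the variational principle of Borwein and Preiss \cite{BP87}, carried out inside the maximum over $f$.

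\begin{lem}\label{lem:minimum}
The sequence $(v_{i})$ can be chosen to converge to a point $v$ at which $\Psi$ attains its minimum, with $\Psi(v)\leq d$.
\end{lem}

\begin{proof}
Let $\epsilon_{m}=4^{-m}\delta_{m+1}$. By \eqref{eq:lower}, $\Psi_{m}$ is bounded below. So we can choose $v_{m+1}$ recursively with
\[
\Psi_{m}(v_{m+1})\leq\min\{\Psi_{m}(v_{m}),\ \inf\Psi_{m}+\epsilon_{m}\}.
\]
Since $\Psi_{m+1}(v_{m+1})=\Psi_{m}(v_{m+1})$, the numbers $\Psi_{m}(v_{m})$ decrease to a limit $\gamma\leq\Psi_{0}(0)\leq d$. For $i>m$,
\[
\Psi_{m}(v_{i})+\delta_{m+1}\|v_{i}-v_{m+1}\|^{2}\leq\Psi_{i}(v_{i})\leq\inf\Psi_{m}+\epsilon_{m}.
\]
Hence $\|v_{i}-v_{m+1}\|\leq2^{-m}$, and the sequence has a limit $v$. Letting $i\to\infty$ gives $\Psi_{m}(v)\leq\gamma\leq\inf\Psi+\epsilon_{m}$. Now let $m\to\infty$.
\end{proof}

Fix this sequence and its limit $v$. Choose $f$ in $\cC$ with $F(v,f)=\Psi(v)$, and write
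\[
x=x(v),\qquad y=y(v),\qquad h=E(f),
\]
\[
u=(u_{1},u_{2})=\sum_{i}\delta_{i}(v-v_{i}),\qquad P=\sum_{i}\delta_{i}\|v-v_{i}\|^{2}.
\]
Define a positive quadratic form on $\cN$ by
\[
Q(g)=\sum_{i}\delta_{i}\|g(v-v_{i})\|^{2}+\sum_{j}\|ge_{j}\|^{2},
\]
and let $Q(\cdot,\cdot)$ be the associated sesquilinear form. Since $\sum\delta_{i}=\delta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:gu}
\|gu\|^{2}\leq\delta Q(g),\quad g\in\cN.
\end{equation}
For $g$ in $\cC$ we have $F(v,g)=\re\tau_{v}(E(g))+2P-Q(g)$. Suppose that $f+g$ belongs to $\cC$. Differentiating along the segment from the maximizer $f$ to $f+g$, we obtain
\begin{equation}\label{eq:euler}
\re\tau_{v}(E(g))\leq2\re Q(f,g),
\end{equation}
and therefore
\begin{equation}\label{eq:concave}
F(v,f+g)\leq F(v,f)-Q(g).
\end{equation}
Finally, $\cN$ is commutative, so $\|g^{*}u\|=\|gu\|$ and
\begin{equation}\label{eq:square}
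\|((f+g)^{*}(f+g)-f^{*}f)u\|=\|(f+g)^{*}gu+fg^{*}u\|\leq2\|gu\|.
\end{equation}

\subsection{The first and second variations}

Let $w=(w_{1},w_{2})$ belong to $K\oplus K$, and put $X=V^{*}w_{1}$ and $Y=W^{*}w_{2}$. For $g$ in $\cC$ and $t>0$,
\[
F(v+tw,g)=F(v,g)+tD(g)+t^{2}G(g),
\]
where
\begin{align*}
D(g)&=-\re(E(g)X,y)-\re(E(g)x,Y)+2\re((2-g^{*}g)u,w),\\
G(g)&=-\re(E(g)X,Y)+\delta\,p(w,g).
\end{align*}
Let $f+g_{t}$ maximize $F(v+tw,\cdot)$ on $\cC$. Since $\Psi(v)\leq\Psi(v+tw)$, it follows from \eqref{eq:concave} that
\begin{equation}\label{eq:basic}
Q(g_{t})\leq tD(f+g_{t})+t^{2}G(f+g_{t}).
\end{equation}
The functions $D$ and $G$ are bounded on $\cC$, so $Q(g_{t})\to0$ as $t\to0$. By \eqref{eq:gu}, the choice of the $e_{j}$ and the bound $\|g_{t}\|\leq2$,
\begin{equation}\label{eq:limit}
\|g_{t}u\|\to0\quad\text{and}\quad E(g_{t})\to0\ \text{strongly}.
\end{equation}

\begin{lem}\label{lem:first}
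We have $Vh^{*}y=2(2-f^{*}f)u_{1}$ and $Whx=2(2-f^{*}f)u_{2}$.
\end{lem}

\begin{proof}
By \eqref{eq:square} and \eqref{eq:limit}, $D(f+g_{t})\to D(f)$. Dividing \eqref{eq:basic} by $t$ and letting $t\to0$ shows that $D(f)\geq0$. But
\[
D(f)=\re\bigl(2(2-f^{*}f)u-(Vh^{*}y\oplus Whx),\,w\bigr),
\]
and $w$ is arbitrary.
\end{proof}

\begin{lem}\label{lem:second}
We have $\|h^{3}\|\leq36\delta$, and hence $\|h\|\leq1/(2\kappa)$.
\end{lem}

\begin{proof}
Let $a$ and $b$ be unit vectors in $H$, and take $w=(Vha,Wh^{*}b)$. Then $X=ha$, $Y=h^{*}b$ and $\|w\|^{2}\leq2$. Write $g=g_{t}$. The operator $E(g)$ belongs to $\cS$, so it commutes with $h$. By Lemma \ref{lem:first},
\begin{align*}
|(E(g)X,y)|&=|(gWa,Vh^{*}y)|=2|(Wa,(2-f^{*}f)g^{*}u_{1})|\leq4\|gu_{1}\|,\\
|(E(g)x,Y)|&=|(gWhx,Vb)|=2|((2-f^{*}f)gu_{2},Vb)|\leq4\|gu_{2}\|.
\end{align*}
Since $D(f)=0$, these estimates together with \eqref{eq:square} and \eqref{eq:gu} give
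\[
D(f+g)=D(f+g)-D(f)\leq8\sqrt{2}\,\|gu\|\leq8\sqrt{2\delta Q(g)}.
\]
Thus $tD(f+g)-Q(g)\leq32\delta t^{2}$. Substituting into \eqref{eq:basic} and using $p(w,f+g)\leq4$, we get
\[
0\leq32\delta+G(f+g_{t})\leq36\delta-\re(E(f+g_{t})ha,h^{*}b).
\]
By \eqref{eq:limit}, letting $t\to0$ gives $\re(h^{3}a,b)\leq36\delta$. The second assertion follows from \eqref{eq:cube} and the choice of $\delta$.
\end{proof}

\begin{lem}\label{lem:step}
The vectors $x$ and $y$ satisfy
\[
\|\tau-[x\otimes y]\|_{\cC}\leq\tfrac{3}{4}d,\qquad\|x-x_{0}\|^{2}+\|y-y_{0}\|^{2}\leq720\kappa^{3}c^{-1}d.
\]
\end{lem}

\begin{proof}
Let $g$ belong to $\cC$. Applying \eqref{eq:euler} to $g-f$ gives
\[
\re\tau_{v}(E(g))-\re\tau_{v}(h)\leq2\re Q(f,g)-2Q(f)\leq\tfrac{1}{2}Q(g)\leq\tfrac{1}{2}(P+\eta).
\]
By Lemma \ref{lem:second}, $2h$ belongs to $E(\cC)$, so $\re\tau_{v}(h)\leq\frac{1}{2}\|\tau_{v}\|_{\cC}$. Taking the maximum over $g$, we conclude that
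\[
\|\tau_{v}\|_{\cC}\leq P+\eta.
\]
On the other hand, \eqref{eq:lower} and Lemma \ref{lem:minimum} give
\[
\|\tau_{v}\|_{\cC}+P\leq d+\eta.
\]
Adding these inequalities yields $\|\tau_{v}\|_{\cC}\leq d/2+\eta=3d/4$. The second one also gives $\frac{\delta}{2}\|v\|^{2}\leq P\leq5d/4$, which implies the remaining estimate.
\end{proof}

\subsection{The factorization theorem}

\begin{thm}\label{thm:open}
Let $\cS$ be a weak-* closed space of commuting operators on $H$ that has a normal dilation with bound $\kappa$ and satisfies \eqref{eq:cube}. Given $x_{0},y_{0}$ in $H$ and $\tau$ in $\cS_{*}$, there are $x,y$ in $H$ such that $\tau=[x\otimes y]$ and
\[
\|x-x_{0}\|^{2}+\|y-y_{0}\|^{2}\leq M\,\|\tau-[x_{0}\otimes y_{0}]\|,
\]
where $M=50000\,\kappa^{3}/c$. In particular, $\cS$ has property $\mathbb{A}_{1}(M/2)$.
\end{thm}

\begin{proof}
Let $d=\|\tau-[x_{0}\otimes y_{0}]\|_{\cC}$. Apply Lemma \ref{lem:step} repeatedly, keeping the vectors fixed if the error becomes zero. We obtain pairs $(x_{j},y_{j})$ with $\|\tau-[x_{j}\otimes y_{j}]\|_{\cC}\leq(3/4)^{j}d$, and the distance in $H\oplus H$ from the $j$-th pair to the next is at most $(3/4)^{j/2}(720\kappa^{3}c^{-1}d)^{1/2}$. Since $\sum_{j\geq0}(3/4)^{j/2}<8$, the pairs converge to a pair with the required properties.
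\end{proof}

\begin{example}
Neither commutativity nor \eqref{eq:cube} can be omitted. The Toeplitz operators on $H^{2}$ have a normal dilation and satisfy \eqref{eq:cube} with $c=1$. Their predual is $L^{1}(\mathbb{T})$, and a nonzero function vanishing on an arc is not of the form $x\overline{y}$ with $x,y\in H^{2}$. The matrices $\left(\begin{smallmatrix}0&A\\0&0\end{smallmatrix}\right)$ with $A\in M_{2}(\mathbb{C})$ commute and have a normal dilation, but $\tr A$ is not a vector functional.
\end{example}

\section{Reflexivity}\label{sec:reflexive}

In this section $\cF$ is a weak-* closed unital subalgebra of $L^{\infty}(\mu)$, for a $\sigma$-finite measure $\mu$. We fix a unital homomorphism $\Phi:\cF\to B(H)$ that is weak-* continuous, completely bounded and bounded below. Put $\cA=\Phi(\cF)$ and $\kappa=\|\Phi\|_{cb}$. By the Krein--Smulian theorem, $\cA$ is weak-* closed and $\Phi$ is a weak-* homeomorphism onto $\cA$. Since $\|\Phi(f)^{k}\|$ is comparable to $\|f\|^{k}$, uniformly in $k$, we have
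\begin{equation}\label{eq:radius}
\|f\|=r(\Phi(f))\leq\|\Phi(f)\|\leq\kappa\|f\|.
\end{equation}

\begin{prop}\label{prop:open}
The conclusion of Theorem \ref{thm:open} holds for $\cA$, with $M=50000\,\kappa^{6}$.
\end{prop}

\begin{proof}
By \eqref{eq:radius} and Lemma \ref{lem:cb}, $\cA$ has a normal dilation with bound $\kappa$ and satisfies \eqref{eq:cube} with $c=\kappa^{-3}$.
\end{proof}

We will prove reflexivity by applying Theorem \ref{thm:open} to $\cA+\mathbb{C}B$, for $B$ in $\AlgLat\cA$. Two lemmas are needed to verify its hypotheses.

\begin{lem}\label{lem:triangular}
Let $0=H_{0}\subseteq H_{1}\subseteq\cdots\subseteq H_{s}=H$ be closed invariant subspaces for $\cA$. If $N\in\AlgLat\cA$ and $NH_{j}\subseteq H_{j-1}$ for $1\leq j\leq s$, then $N=0$.
\end{lem}

\begin{proof}
Write operators as block matrices with respect to the spaces $G_{j}=H_{j}\ominus H_{j-1}$. For $z\neq0$, let $D_{z}$ act as $z^{j}$ on $G_{j}$. Set $\Phi_{z}(f)=D_{z}^{-1}\Phi(f)D_{z}$ and $N_{z}=D_{z}^{-1}ND_{z}$. This conjugation multiplies the $(i,j)$ entry by $z^{j-i}$. Since $\Phi(f)$ is upper triangular, $\Phi_{z}(f)$ is a polynomial in $z$. Since $D_{z}$ is unitary for $|z|=1$, the maximum principle gives $\|\Phi_{t}\|_{cb}\leq\kappa$ for $0<t\leq1$. So \eqref{eq:radius} and Proposition \ref{prop:open} apply to each $\Phi_{t}$, with constants independent of $t$. Moreover, $N_{t}\in\AlgLat\Phi_{t}(\cF)$.

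Suppose that $N\neq0$. Choose a nonzero entry $N_{ij}$ for which $q=j-i\geq1$ is as small as possible. Choose $x_{0}\in G_{j}$ and $y_{0}\in G_{i}$ with $(Nx_{0},y_{0})\neq0$. As $t\to0$, the operators $t^{-q}N_{t}$ converge in norm to an operator $N'$ with $(N'x_{0},y_{0})=(Nx_{0},y_{0})$.

Now $(\Phi_{t}(f)x_{0},y_{0})=t^{q}(\Phi(f)x_{0},y_{0})$ and $\|f\|\leq\|\Phi_{t}(f)\|$. Hence the norm of $[x_{0}\otimes y_{0}]$ on $\Phi_{t}(\cF)$ tends to zero. Proposition \ref{prop:open} gives $x_{t}\to x_{0}$ and $y_{t}\to y_{0}$ such that $[x_{t}\otimes y_{t}]$ vanishes on $\Phi_{t}(\cF)$. Then $(t^{-q}N_{t}x_{t},y_{t})=0$. In the limit $(N'x_{0},y_{0})=0$, which is a contradiction.
\end{proof}

The use of the Cauchy transform in the next proof follows Thomson \cite{Tho86} and Trent \cite{Tre87}.

\begin{lem}\label{lem:commute}
Every $B$ in $\AlgLat\cA$ commutes with $\cA$.
\end{lem}

\begin{proof}
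Fix $f$ in $\cF$, and put $N=B\Phi(f)-\Phi(f)B$. Then $N\in\AlgLat\cA$. We use $\Phi$ to regard each $[x\otimes y]$ as a functional on $\cF$. For $a,b$ in $\cF$, the hypothesis on $B$ gives
\begin{equation}\label{eq:local}
[x\otimes y]=0\text{ on }ab\cF\quad\Longrightarrow\quad(\Phi(b)B\Phi(a)x,y)=0.
\end{equation}
Let $\cE$ be the linear span of the weak-* continuous functionals on $\cF$ that vanish on $(f-\lambda)\cF$ for some $\lambda\in\mathbb{C}$. Let $\cI\subseteq\cF$ be the annihilator of $\cE$. It is an ideal, being the intersection of the weak-* closures of the ideals $(f-\lambda)\cF$.

\emph{Step 1. If $[x\otimes y]$ vanishes on $\cI$, then $(Nx,y)=0$.}
Such a functional lies in the norm closure of $\cE$. By Proposition \ref{prop:open}, $(x,y)$ is then a limit of pairs whose functionals lie in $\cE$. So we may assume that $[x\otimes y]\in\cE$. In this case it vanishes on $\prod_{j}(f-\lambda_{j})\cF$, for finitely many distinct scalars $\lambda_{j}$. Let $p_{j}$ be the Lagrange interpolation polynomials for these points, and put $A_{j}=\Phi(p_{j}(f))$, so that $\sum A_{j}=I$. The polynomials $(z-\lambda_{j})p_{j}$, and $p_{i}p_{j}$ for $i\neq j$, are divisible by $\prod_{k}(z-\lambda_{k})$. Hence \eqref{eq:local} gives
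\begin{align*}
(B\Phi(f)x,y)&=\sum_{j}\lambda_{j}(BA_{j}x,y)=\sum_{j}\lambda_{j}(A_{j}BA_{j}x,y)\\
&=\sum_{j}\lambda_{j}(A_{j}Bx,y)=(\Phi(f)Bx,y).
\end{align*}

\emph{Step 2. If $a\in\cI$ and $\chi$ is a bounded Borel function on $\mathbb{C}$, then $\chi(f)a\in\cF$.}
Let $w\in L^{1}(\mu)$ annihilate $\cF$. By Fubini's theorem, $\int|w||f-\lambda|^{-1}d\mu<\infty$ for almost every $\lambda$ in the plane. For these $\lambda$, integration against $w/(f-\lambda)$ annihilates $(f-\lambda)\cF$, and hence it annihilates $a$. So the image of the measure $aw\,d\mu$ under $f$ is a compactly supported measure whose Cauchy transform vanishes almost everywhere. Such a measure is zero. Thus $\int\chi(f)aw\,d\mu=0$, and the claim follows because $\cF$ is weak-* closed.

\emph{Step 3. If $a,b\in\cI$, then $\Phi(b)N\Phi(a)=0$.}
Approximate $f$ uniformly by a function $g=\sum_{j}\lambda_{j}\chi_{j}(f)$, where the $\chi_{j}$ are the characteristic functions of a finite Borel partition of $\mathbb{C}$. By Step 2, $a_{j}=\chi_{j}(f)a$ and $b_{j}=\chi_{j}(f)b$ belong to $\cF$. Since $a_{j}b_{i}=0$ for $i\neq j$, \eqref{eq:local} gives
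\[
\Phi(b)B\Phi(ga)=\sum_{j}\lambda_{j}\Phi(b_{j})B\Phi(a_{j})=\Phi(gb)B\Phi(a).
\]
Now let $g$ tend to $f$.

To finish, let $H_{2}$ be the closed span of $\Phi(\cI)H$, and let $H_{1}$ consist of the vectors in $H_{2}$ annihilated by $\Phi(\cI)$. Both subspaces are invariant for $\cA$. Step 1 shows that $NH\subseteq H_{2}$ and $NH_{1}=0$. Step 3 then shows that $NH_{2}\subseteq H_{1}$. By Lemma \ref{lem:triangular}, $N=0$.
\end{proof}

\begin{thm}\label{thm:reflexive}
Let $\cF$ be a weak-* closed unital subalgebra of $L^{\infty}(\mu)$, and let $\Phi:\cF\to B(H)$ be a unital homomorphism that is weak-* continuous, completely bounded and bounded below. Then $\Phi(\cF)$ is reflexive and has property $\mathbb{A}_{1}(r)$, with $r=25000\,\|\Phi\|_{cb}^{6}$.
\end{thm}

\begin{proof}
The second assertion is contained in Proposition \ref{prop:open}. Let $B$ belong to $\AlgLat\cA$. By Lemma \ref{lem:commute}, the weak-* closed space $\cS=\cA+\mathbb{C}B$ consists of commuting operators. In particular, the spectral radius is a seminorm on $\cS$. Put
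\[
\gamma=\inf\{\|(B+\Phi(f))^{3}\|:f\in\cF\}.
\]

Suppose that $\gamma>0$, so that $B\notin\cA$. Consider $A=B+\Phi(f)$. If $\|f\|\geq2\|B\|$, then \eqref{eq:radius} gives $r(A)\geq\|f\|/2\geq\|A\|/(4\kappa)$. Otherwise $\|A\|\leq3\kappa\|B\|$, while $\|A^{3}\|\geq\gamma$. It follows that $\cS$ satisfies \eqref{eq:cube} for some $c>0$. The map $(f,\lambda)\mapsto\Phi(f)+\lambda B$ is a completely bounded bijection from $\cF\oplus\mathbb{C}\subseteq L^{\infty}(\mu)\oplus\mathbb{C}$ onto $\cS$. By the open mapping theorem and Lemma \ref{lem:cb}, $\cS$ has a normal dilation. Theorem \ref{thm:open} now provides $x$ and $y$ such that $[x\otimes y]$ vanishes on $\cA$ and $(Bx,y)=1$. This contradicts $B\in\AlgLat\cA$.

Hence $\gamma=0$. Choose $f_{j}$ with $\|(B+\Phi(f_{j}))^{3}\|\to0$. By \eqref{eq:radius},
\[
\|f_{i}-f_{j}\|\leq r(B+\Phi(f_{i}))+r(B+\Phi(f_{j})),
\]
so $f_{j}$ converges in norm to some $f$. The operator $N=B+\Phi(f)$ belongs to $\AlgLat\cA$, commutes with $\cA$ and satisfies $N^{3}=0$. Lemma \ref{lem:triangular}, with $H_{j}=\ker N^{j}$, gives $N=0$. Thus $B\in\cA$.
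\end{proof}

\section{Commuting tuples}\label{sec:commuting}

Let $\Omega$ be the open unit polydisk or ball in $\mathbb{C}^{n}$, and let $T$ be a commuting $n$-tuple on $H$. A \textbf{normal boundary dilation} of $T$ is a commuting normal tuple $U$ on a space containing $H$, with joint spectrum in $\partial\Omega$, such that $p(T)=P_{H}p(U)|_{H}$ for every polynomial $p$. By And\^o's theorem \cite{And63}, every pair of commuting contractions has such a dilation over the bidisk. The tuple $T$ is \textbf{absolutely continuous} if $p\mapsto p(T)$ extends to a weak-* continuous representation $f\mapsto f(T)$ of $H^{\infty}(\Omega)$.

\begin{thm}\label{thm:tuple}
Let $T$ be an absolutely continuous commuting tuple with a normal boundary dilation, and suppose that $\|f(T)\|=\|f\|_{\infty}$ for all $f$ in $H^{\infty}(\Omega)$. Then
\[
\mathrm{W}(T)=\{f(T):f\in H^{\infty}(\Omega)\}.
\]
This algebra is reflexive and has property $\mathbb{A}_{1}(25000)$.
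\end{thm}

\begin{proof}
The algebra $H^{\infty}(\Omega)$ is weak-* closed in $L^{\infty}(\Omega)$. The dilation shows that the functional calculus is completely contractive on polynomials. Every matrix over $H^{\infty}(\Omega)$ is the weak-* limit of the Ces\`aro means of its homogeneous expansion, and these means have no larger norm. So the functional calculus is completely contractive, and its range lies in $\mathrm{W}(T)$. Now apply Theorem \ref{thm:reflexive}.
\end{proof}

For $n=1$ this gives a new proof of the theorems in \cite{Ber88,Che88,BC88}, apart from the value of the constant, which Bercovici showed to be $1$.

A subset of $\Omega$ is \textbf{dominating} if the supremum of $|f|$ over it equals $\|f\|_{\infty}$ for every $f$ in $H^{\infty}(\Omega)$. Let $\sigma(T)$ denote the Taylor spectrum of $T$.

\begin{cor}\label{cor:taylor}
Let $T$ be a commuting tuple with a normal boundary dilation, and suppose that $\sigma(T)\cap\Omega$ is dominating. Then $T$ has a nontrivial common invariant subspace. If $T$ is absolutely continuous, then $\mathrm{W}(T)$ is reflexive. In particular, these conclusions hold for every pair of commuting contractions whose Taylor spectrum is dominating in the bidisk.
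\end{cor}

\begin{proof}
Suppose first that $T$ is absolutely continuous. Let $f\in H^{\infty}(\Omega)$ and $\lambda\in\sigma(T)\cap\Omega$. We can write $f-f(\lambda)=\sum_{i}(z_{i}-\lambda_{i})g_{i}$ with $g_{i}\in H^{\infty}(\Omega)$. This is elementary for the polydisk, and for the ball it is the solution of Gleason's problem \cite[Section 6.6]{Rud80}. If $f(T)-f(\lambda)$ were invertible, we would have $\sum_{i}(T_{i}-\lambda_{i})B_{i}=I$ for some operators $B_{i}$ commuting with $T$. This would force $\lambda\notin\sigma(T)$ \cite[Lemma 1.1]{Tay70}. Hence $|f(\lambda)|\leq\|f(T)\|$. So the functional calculus is isometric, and Theorem \ref{thm:tuple} applies. A commutative reflexive algebra on a space of dimension greater than one has a nontrivial invariant subspace.

It remains to recall why a tuple $T$ as in the statement with no nontrivial invariant subspace would be absolutely continuous. For the ball, a tuple satisfying von Neumann's inequality is absolutely continuous unless it has a nonzero normal direct summand with spectrum in the sphere \cite{Esc97}. Such a summand gives an invariant subspace.

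For the polydisk, no $T_{i}$ is a scalar of modulus one, since $\sigma(T)$ meets $\Omega$. Also, no $T_{i}$ has a nontrivial hyperinvariant subspace. By \cite[Theorem II.5.4]{SF70}, for each $i$ either $T_{i}^{k}\to0$ or $T_{i}^{*k}\to0$ strongly. Apply the de la Vall\'ee Poussin kernel of order $k$ in each variable in turn. This writes a polynomial $p$ as $q_{0}+\sum_{i}z_{i}^{k}q_{i}$, where $\|q_{i}\|_{\infty}\leq4^{n}\|p\|_{\infty}$, and $q_{0}$ depends linearly on finitely many Taylor coefficients of $p$. Thus for unit vectors $x$ and $y$,
\[
|(p(T)x,y)|\leq\|q_{0}\|_{\infty}+4^{n}\|p\|_{\infty}\sum_{i}\min\{\|T_{i}^{k}x\|,\|T_{i}^{*k}y\|\}.
\]
Consequently $p_{j}(T)\to0$ weakly whenever $p_{j}\to0$ boundedly and pointwise on $\Omega$. Taking weak limits along Ces\`aro means now gives the required representation of $H^{\infty}(\Omega)$, as in \cite{Apo80,Esc01}.
\end{proof}

\section{Noncommuting tuples}\label{sec:noncommuting}

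Fix $n\geq2$. Kennedy proved in \cite{Ken13} that a weak-* continuous representation of $\cL_{n}$ has weakly closed range if it takes $(L_{1},\ldots,L_{n})$ to an isometric tuple. In this section we construct a weak-* continuous, completely isometric representation of $\cL_{n}$ whose range is weakly dense in $B(H)$.

There are two earlier examples of a related kind. Loebl and Muhly \cite{LM78} found weak-* closed reductive algebras that are not self-adjoint. Read \cite{Read05} found an isometric pair generating $B(H)$ as a weakly closed algebra, but by Kennedy's theorem this pair has no weak-* continuous functional calculus. Counterexamples to the transitive algebra problem \cite{OAI26} and the invariant subspace problem (see \cite{Bad26}) have also been announced recently. We do not use them. Like the latter construction, ours joins finite-dimensional blocks by rapidly decreasing perturbations.

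\subsection{The finite-dimensional blocks}

For $m\geq1$ we define a directed graph whose edges have labels in $\{1,\ldots,n\}$ and positive weights. It has vertices $r_{u}$ and $s_{u}$ for all words $u$ with $|u|\leq m$, where $s_{u}$ is identified with $r_{u}$ when $|u|=m$. Write $o=r_{\varnothing}$. The edges are as follows.
\begin{enumerate}
\item There is a path from $o$ to $s_{\varnothing}$ through $2m+1$ additional vertices. Its label is $\omega=1^{2m+1}2$, and its edges have weight $1$.
\item For $|u|<m$ and each $i$, there is an edge from $s_{u}$ to $s_{ui}$ with label $i$ and weight $1/n$.
\item For $|u|<m$ and each $i$, there is an edge from $r_{iu}$ to $r_{u}$ with label $i$ and weight $1$.
\end{enumerate}
At each vertex, the incoming edges have distinct labels, the outgoing edges have distinct labels, and the outgoing weights sum to $1$. The weight $\wt(\gamma)$ of a path $\gamma$ is the product of the weights of its edges. By a \textbf{circuit} we mean a path from $o$ to its first return to $o$. The circuits have length $p=4m+2$, weight $n^{-m}$ and labels $\omega vv$ with $|v|=m$.

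Every path of length at least $2p$ is determined by its label. Indeed, every path is part of a concatenation of circuits, and in the label of such a concatenation the word $\omega$ occurs only at the start of a circuit. A path of length at least $2p$ contains a whole circuit, so its label locates a visit to $o$. The labels then determine the path in both directions from that visit.

Let $G^{(m)}$ be the Hilbert space with orthonormal basis $\{e_{a}\}$ indexed by the vertices. Define $\theta$ and $\rho$ in $(0,1)$ by
\[
\theta=\rho^{2p}=1-n^{-3m/2}.
\]
Then $\theta>1/2$, and $\rho\to1$ as $m\to\infty$. Define a tuple $B=B^{(m)}$ on $G^{(m)}$ as follows. If there is an edge from $a$ to $b$ with label $i$ and weight $t$, put $B_{i}e_{b}=\rho\sqrt{t}\,e_{a}$. If no edge into $b$ has label $i$, put $B_{i}e_{b}=0$. Then $\sum_{i}B_{i}B_{i}^{*}=\rho^{2}I$, so $B$ is strictly contractive. We have
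\begin{equation}\label{eq:paths}
(B_{w}e_{b},e_{a})=\rho^{|w|}\wt(\gamma)^{1/2}
\end{equation}
if there is a path $\gamma$ from $a$ to $b$ with label $w$, and this entry is zero otherwise.

\begin{lem}\label{lem:norm}
For every matrix $F$ over $\cL_{n}$, we have $\|F(B^{(m)})\|\to\|F\|$ as $m\to\infty$.
\end{lem}

\begin{proof}
Fix $\ell$, let $m>\ell$, and put $j=m-\ell$. For $|u|=j$, define an isometry $J_{u}$ from $\operatorname{span}\{\xi_{\alpha}:|\alpha|\leq\ell\}$ into $G^{(m)}$ by $J_{u}\xi_{\alpha}=e_{r_{\alpha u}}$. The map
\[
\Theta_{m}(X)=n^{-j}\sum_{|u|=j}J_{u}^{*}XJ_{u}
\]
is completely contractive. Since $\ell$ is arbitrary, it is enough to show that
\[
(\Theta_{m}(f(B))\xi_{\alpha},\xi_{\beta})\to(f\xi_{\alpha},\xi_{\beta}),\quad f\in\cL_{n},\ |\alpha|,|\beta|\leq\ell.
\]

By \eqref{eq:paths}, the left side is the sum of the numbers $n^{-j}a_{w}\rho^{|w|}\wt(\gamma)^{1/2}$, over all $u$ and all paths $\gamma$ from $r_{\beta u}$ to $r_{\alpha u}$. Here $w$ is the label of $\gamma$, and $a_{w}$ is the Fourier coefficient of $f$. A path that avoids $o$ exists exactly when $\beta=w\alpha$ for some $w$. These paths contribute $\rho^{|\beta|-|\alpha|}(f\xi_{\alpha},\xi_{\beta})$ in total, which has the required limit.

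If $\gamma$ meets $o$, then its label begins with $\beta u$, so the label determines both $u$ and $\gamma$. Such a path consists of the direct path to $o$, then $q\geq0$ circuits, and then part of a circuit ending at $r_{\alpha u}$. The possible final parts have total weight $n^{-|\alpha u|}\leq n^{-j}$. By the Cauchy--Schwarz inequality, the squared modulus of the total contribution of these paths is at most
\[
\|f\|^{2}\,n^{-2j}\sum_{|u|=j}\sum_{q\geq0}\theta^{q}n^{-j}=\|f\|^{2}\,n^{2\ell-m/2}.
\]
This tends to zero.
\end{proof}

The next lemma uses the standard correspondence between wandering vectors and isometries in $\cL_{n}$ (see \cite{DP99}).

\begin{lem}\label{lem:kill}
Given $k\geq1$ and $\epsilon>0$, the following holds for all sufficiently large $m$. For every subspace $Y$ of $G^{(m)}$ with $\dim Y\leq k$, there is an isometry $g$ in $\cL_{n}$ such that
\[
g(B^{(m)})^{*}Y=0\quad\text{and}\quad\|g\vac-\vac\|<\epsilon.
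\]
\end{lem}

\begin{proof}
For an operator $Z$ on $G^{(m)}$, put $\zeta_{Z}=\sum_{w}\overline{\tr(B_{w}Z)}\,\xi_{w}$. By \eqref{eq:strict} this vector belongs to $F_{n}^{2}$. It satisfies
\[
(f\vac,\zeta_{Z})=\tr(f(B)Z),\qquad R_{i}^{*}\zeta_{Z}=\zeta_{B_{i}Z}.
\]

Let $\gamma$ be a path from $a$ to $b$ of length at least $2p$, with label $w$. No other path has this label, so $|\tr(B_{w}Z)|^{2}=\rho^{2|w|}\wt(\gamma)|(Ze_{a},e_{b})|^{2}$. For fixed $a$, $b$ and $q\geq2$, consider the paths that go from $a$ to $o$ in fewer than $p$ steps, make $q$ circuits, and then go to $b$ in fewer than $p$ steps. Their total weight is at least $n^{-m}$, and their lengths lie between $2p$ and $(q+2)p$. Therefore, in terms of the Hilbert--Schmidt norm,
\[
\|\zeta_{Z}\|^{2}\geq n^{-m}\sum_{q\geq2}\theta^{q+2}\|Z\|_{2}^{2}\geq\frac{n^{m/2}}{16}\|Z\|_{2}^{2}.
\]

Let $\cZ=\{\zeta_{Z}:Z=ZP_{Y}\}$. This finite-dimensional subspace is invariant under each $R_{i}^{*}$. For $Z=ZP_{Y}$ we have $|(\vac,\zeta_{Z})|^{2}=|\tr Z|^{2}\leq k\|Z\|_{2}^{2}$. Hence
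\[
\|P_{\cZ}\vac\|^{2}\leq16k\,n^{-m/2}.
\]
For large $m$, the vector $\nu=\vac-P_{\cZ}\vac$ is therefore nonzero, and $\nu/\|\nu\|$ is within $\epsilon$ of $\vac$.

Let $R$ be a nonempty product of the $R_{i}$. Then $R\nu$ belongs to $\cZ^{\perp}$, so $(R\nu,\nu)=(R\nu,\vac)=0$. Thus $\nu/\|\nu\|$ is wandering for $(R_{1},\ldots,R_{n})$. It follows that there is an isometry $g$ commuting with each $R_{i}$ such that $g\vac=\nu/\|\nu\|$. Then $g\in\cL_{n}$, and $\tr(g(B)Z)=0$ whenever $Z=ZP_{Y}$. This says that $P_{Y}g(B)=0$.
\end{proof}

\subsection{The construction}

\begin{thm}\label{thm:counter}
For every $n\geq2$ there is a contractive $n$-tuple $T$ on a separable Hilbert space $H$ such that
\begin{enumerate}
\item the map $L_{w}\mapsto T_{w}$ extends to a weak-* continuous, completely isometric representation $\Phi$ of $\cL_{n}$,
\item $\mathrm{W}(T)=B(H)$.
\end{enumerate}
In particular, $T$ has no nontrivial invariant subspace, and $\Phi(\cL_{n})$ is a proper weak-* closed subalgebra of $B(H)$ that is weakly dense.
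\end{thm}

\begin{proof}
We construct finite-dimensional spaces $H_{1}\subseteq H_{2}\subseteq\cdots$ and strictly contractive tuples $T^{(j)}$ that generate $B(H_{j})$ as a unital algebra. Start with $H_{1}=\mathbb{C}$, $T^{(1)}=0$ and $C_{0}=1$.

Given $T^{(j)}$, choose $C_{j}\geq C_{j-1}$ such that every contraction on $H_{j}$ equals $f(T^{(j)})$ for some $f\in\cL_{n}$ with $\|f\|\leq C_{j}$. Put $\epsilon_{j}=2^{-j}/C_{j}$. By Lemma \ref{lem:kill} and \eqref{eq:strict}, we can choose $m_{j}\geq j$ with the following property. For every subspace $Y$ of $G_{j}=G^{(m_{j})}$ with $\dim Y\leq j$, there is an isometry $g\in\cL_{n}$ such that
\begin{equation}\label{eq:kill}
g(B^{(m_{j})})^{*}Y=0,\qquad\|g(T^{(j)})-I\|\leq\epsilon_{j}.
\end{equation}
Let $H_{j+1}=H_{j}\oplus G_{j}$. Since $n\geq2$, the $n$-tuples generating $B(H_{j+1})$ form a nonempty Zariski open set, which is dense. So we can choose a strictly contractive generating tuple $T^{(j+1)}$ with
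\[
\|f(T^{(j+1)})-f(T^{(j)})\oplus f(B^{(m_{j})})\|\leq\epsilon_{j}\|f\|,\quad f\in\cL_{n}.
\]

Let $H=H_{1}\oplus G_{1}\oplus G_{2}\oplus\cdots$, and let $P_{j}$ be the projection onto $H_{j}$. Define weak-* continuous representations of $\cL_{n}$ on $H$ by
\[
\Phi_{j}(f)=f(T^{(j)})\oplus\bigoplus_{i\geq j}f(B^{(m_{i})}).
\]
They are completely isometric by Lemma \ref{lem:norm}. Since $\|\Phi_{j+1}-\Phi_{j}\|\leq\epsilon_{j}$, they converge in norm to a weak-* continuous, completely isometric representation $\Phi$, with $\|\Phi-\Phi_{j}\|\leq2\epsilon_{j}$. The tuple $T=(\Phi(L_{1}),\ldots,\Phi(L_{n}))$ is contractive and satisfies (1).

To prove (2), let $X$ be a contraction on $H$, let $x_{1},\ldots,x_{k}$ be unit vectors, and let $j\geq k$. Choose $f_{j}$ with $\|f_{j}\|\leq C_{j}$ and $f_{j}(T^{(j)})=P_{j}X|_{H_{j}}$. For $i\geq j$, define $f_{i+1}=f_{i}g_{i}$ recursively, where $g_{i}$ is given by \eqref{eq:kill} at stage $i$ for the span of the $G_{i}$-components of $\Phi(f_{i})^{*}x_{1},\ldots,\Phi(f_{i})^{*}x_{k}$. Then $\|f_{i}\|\leq C_{j}$ for all $i\geq j$.

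Let $x$ be one of $x_{1},\ldots,x_{k}$, and put $z_{i}=\Phi(f_{i})^{*}x$. Then $z_{i+1}=\Phi(g_{i})^{*}z_{i}$, and the choice of $g_{i}$ gives
\[
P_{i+1}\Phi_{i}(g_{i})^{*}z_{i}=g_{i}(T^{(i)})^{*}P_{i}z_{i}.
\]
It follows that
\[
\|P_{i+1}z_{i+1}-P_{i}z_{i}\|\leq3\epsilon_{i}C_{j}\leq3\cdot2^{-i}.
\]
Also $\|P_{j}z_{j}-P_{j}X^{*}P_{j}x\|\leq2\epsilon_{j}C_{j}=2\cdot2^{-j}$. Hence $\|P_{i}z_{i}-P_{j}X^{*}P_{j}x\|\leq8\cdot2^{-j}$ for every $i\geq j$.

Let $f$ be the weak-* limit of a subsequence of $(f_{i})$. Along this subsequence, $P_{i}z_{i}$ converges weakly to $\Phi(f)^{*}x$. Therefore
\[
\|\Phi(f)^{*}x_{s}-P_{j}X^{*}P_{j}x_{s}\|\leq8\cdot2^{-j},\quad1\leq s\leq k.
\]
Since $j$ can be arbitrarily large, $X^{*}$ lies in the strong closure of $\Phi(\cL_{n})^{*}$. Thus $\Phi(\cL_{n})$ is weakly dense in $B(H)$. By weak-* continuity it is contained in $\mathrm{W}(T)$, which proves (2).

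Finally, $\Phi(\cL_{n})$ is weak-* closed by the Krein--Smulian theorem. It is not all of $B(H)$, because it has the character $\Phi(f)\mapsto(f\vac,\vac)$.
\end{proof}

\end{document}
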